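\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\mode}{mode}
\DeclareMathOperator{\proj}{proj}

\title{Unconditional Dichotomy of Promise CSPs\\ with Bounded Alternation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a Promise Constraint Satisfaction Problem (PCSP), one must tell instances that satisfy a strong version of their constraints from instances that do not satisfy a weak version. Brakensiek, Guruswami, and Sandeep classified the Boolean PCSPs containing the predicate $x\le y$, under the Rich $2$-to-$1$ Conjecture.

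We prove a dichotomy that needs no conjecture, holds over all finite domains, and does not require an order predicate. Its only hypothesis is \emph{bounded alternation}: a polymorphism changes its value a bounded number of times while inputs equal to one fixed symbol are successively replaced by another fixed symbol. This covers all linearly ordered PCSPs, and all Boolean PCSPs containing a non-trivial relaxation of $x_1\le\dots\le x_m$.

The criterion is an extension of the Shapley value to finite domains. If there are polymorphisms with arbitrarily small Shapley values, then the singleton linear programming relaxation decides the PCSP, and semidefinite programming solves it robustly. Otherwise the PCSP is NP-hard, even with a constant gap. We also show that the Boolean characterization by symmetric polymorphisms already fails for an ordered PCSP on three elements.
\end{abstract}

\section{Introduction}

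A constraint satisfaction problem (CSP) asks whether variables can be given values so that a list of constraints, drawn from a fixed set of predicates, all hold. Each finite-domain CSP is in P or NP-complete. Schaefer~\cite{Sch78} showed this for two-element domains, and Bulatov~\cite{Bul17} and Zhuk~\cite{Zhu20} showed it in general. The side on which a problem falls is determined by its \emph{polymorphisms}, the operations that combine solutions into solutions.

Promise CSPs (PCSPs)~\cite{AGH17} pair each predicate with a weaker one, and ask to separate strongly satisfiable instances from those that are not weakly satisfiable. Polymorphisms still determine the complexity~\cite{BG21,BBKO21}, but only special classes have been classified. In the Boolean case these include symmetric predicates~\cite{BG21,FKOS19} and linear threshold polymorphisms~\cite{BK24}.

Our starting point is the theorem of Brakensiek, Guruswami, and Sandeep~\cite{BGS23} on Boolean \emph{ordered} PCSPs, which contain the predicate $x\le y$. Such a PCSP is in P if it has polymorphisms with arbitrarily small Shapley values. Otherwise it is NP-hard, provided that the Rich $2$-to-$1$ Conjecture~\cite{BKM21} holds. Banakh and Michno~\cite{BM26} carried parts of this analysis over to unate and polynomial threshold polymorphisms, again on the Boolean domain and with hardness under the same conjecture. Recent preprints establish the $4$-to-$1$ and $2$-to-$1$ conjectures with perfect completeness~\cite{FMW26,OAI26b}. Those statements do not provide richness, and an example in~\cite{BGS23} shows that decoding by Shapley values breaks down without it.

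We study a much larger class. Let $A,B$ be finite sets and $a,b\in A$ distinct. An \emph{$(a,b)$-chain} is a sequence in $A^n$ in which each term arises from the previous one by turning some entries from $a$ into $b$. The \emph{alternation} $\alt(f)$ of $f:A^n\to B$ is the largest number of times that $f$ changes its value along an $(a,b)$-chain, over all $a,b$. For Boolean functions this notion goes back to Markov~\cite{Mar58}. A template has \emph{bounded alternation} if a single constant bounds $\alt(f)$ for all of its polymorphisms.

In Section~\ref{sec:prelims} we define Shapley values of arbitrary functions $A^n\to B$. They agree with the usual ones for monotone Boolean functions. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a PCSP template with bounded alternation over finite domains $A,B$.
\begin{enumerate}
\item Suppose that for every $\eps>0$ some polymorphism of $\Gamma$ has all Shapley values at most $\eps$. Then $\PCSP(\Gamma)$ is decided in polynomial time by the singleton Basic LP relaxation, and it is robustly solvable.
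\item Otherwise $\PCSP(\Gamma)$ is NP-hard. In fact, for some $\delta>0$, it is NP-hard to distinguish strongly satisfiable instances from those in which no assignment weakly satisfies a $1-\delta$ fraction of the constraints.
\end{enumerate}
If $|A|=2$, the first case holds exactly when $\Gamma$ has symmetric polymorphisms of arbitrarily large arity.
\end{theorem}

Bounded alternation is often forced by a single pair of predicates.

\begin{corollary}\label{cor:main}
The dichotomy of Theorem~\ref{thm:main} holds for
\begin{enumerate}
\item[(a)] every finite-domain template containing a pair $(\le_A,\le_B)$, where $\le_A$ is a linear order on $A$ and $\le_B$ is a partial order on $B$;
\item[(b)] every Boolean template containing, for some $m$, a pair $(P,Q)$ with $P\supseteq\{x\in\{0,1\}^m: x_1\le\dots\le x_m\}$ and $Q\ne\{0,1\}^m$.
\end{enumerate}
\end{corollary}

Symmetric monotone Boolean functions are threshold functions. Thus the case $A=B=\{0,1\}$ of (a) already gives the main theorem of~\cite{BGS23} without its conjecture. Part (b) goes well past monotone or unate functions. For example, take $m=4$, let $P$ consist of the sorted tuples, and let $Q$ omit only $0101$ and $1010$. The polymorphisms of this pair include $x\oplus y$ and the indicator function of every antichain, and the corollary classifies all templates that contain the pair.

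\paragraph{Algorithm Overview.}
We show that a polymorphism with small Shapley values is nearly constant under almost every i.i.d.\ input distribution. This extends a theorem of Kalai~\cite{Kal04} on monotone Boolean functions. We then round a fractional value to the likeliest output of the polymorphism. For this to work, the fractional values must avoid a set of small measure. The singleton LP relaxation (see Ciardo and \v{Z}ivn\'y~\cite{CZ23}) leaves enough freedom to do so, and so does a Gaussian perturbation of an SDP solution. The robust algorithm picks a random scale, as in Barto and Kozik~\cite{BK16}. Robust algorithms for particular families of polymorphisms, such as majority, were given in~\cite{BGS25,BCGPZ26}.

\paragraph{Hardness Overview.}
We place the coordinates of a polymorphism on a circle, cut the circle into random arcs, and identify the coordinates in each arc. Bounded alternation has two consequences for this random minor. First, it depends on the placement in a Lipschitz way. Second, if it barely changes when the placement is rotated, then it has small Shapley values. The latter is an approximate form of the principle that cyclic symmetry forces a sharp threshold~\cite{FK96}, and is in the spirit of Barto's result on cyclic monotone polymorphisms~\cite{Bar18}. So in the second case of Theorem~\ref{thm:main}, every polymorphism yields a Lipschitz function that detects a rotation. This is the main new step of the hardness proof.

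To derive hardness from such functions, we adapt OpenAI's analysis of independent sets in $3$-colorable graphs~\cite{OAI26a}. That work introduced the weighted sums of circle phases, the lists attached to sets of layers, their alignment, and the absorption of shifts by a layer of full weight. Our version uses a deterministic alignment lemma, and Brouwer's theorem in place of random weights. We prove it in full, starting from ordinary Label Cover.

\paragraph{On the limits of the dichotomy.}
Larger domains require a different algorithm. We give a tractable ordered template with $|A|=3$ that has no symmetric polymorphism of arity above one, and on which the BLP+Affine algorithm used in~\cite{BGS23} fails. We also show that extending Corollary~\ref{cor:main}(a) from linear orders to lattices would give a dichotomy for all Boolean PCSPs. We do not settle that problem. In particular, our theorem does not apply to templates having parity or alternating threshold polymorphisms of unbounded arity.

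\paragraph{Organization.}
Section~\ref{sec:prelims} sets up Shapley values and a junta lemma. Sections~\ref{sec:alg} and~\ref{sec:hard} prove the two cases of Theorem~\ref{thm:main}. Section~\ref{sec:sym} proves its last sentence and gives the two examples.

\section{Preliminaries}\label{sec:prelims}

\noindent\textbf{Notations.}
We write $[n]=\{1,\dots,n\}$, and $\|\cdot\|$ is the Euclidean norm. For $\emptyset\ne S\subseteq A$, let $\Delta(S)$ be the simplex of distributions supported in $S$. We write $\mu\sim\Delta(S)$ for a uniform point of it. The distribution $\nu$ picks a uniform nonempty $S\subseteq A$ and then $\mu\sim\Delta(S)$. Products of intervals or circles carry the sup metric and the uniform measure.

\paragraph{PCSPs and Polymorphisms.}
A \emph{template} $\Gamma$ is a finite set of pairs $(P,Q)$ with $P\subseteq A^r$ and $Q\subseteq B^r$, such that one map $A\to B$ sends each $P$ into its $Q$. Throughout, $k$ is the largest arity $r$. An instance is a list of constraints, each consisting of a tuple of variables and a pair $(P,Q)$. An assignment into $A$ satisfies a constraint \emph{strongly} if it maps the tuple into $P$. An assignment into $B$ satisfies it \emph{weakly} if it maps the tuple into $Q$. The problem $\PCSP(\Gamma)$ is to accept the strongly satisfiable instances and reject those that are not weakly satisfiable.

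We call $\PCSP(\Gamma)$ \emph{robustly solvable} if for each $\delta>0$ there are $\eps>0$ and a randomized polynomial time algorithm with the following guarantee. If a $1-\eps$ fraction of the constraints can be strongly satisfied, its output weakly satisfies at least a $1-\delta$ fraction in expectation.

Let $\Omega$ be a finite nonempty set. A function $f:A^\Omega\to B$ is a \emph{polymorphism} if, for every $(P,Q)\in\Gamma$ and every matrix whose columns are indexed by $\Omega$ and lie in $P$, applying $f$ to the rows gives a tuple of $Q$. For $\pi:\Omega\to\Omega'$, the \emph{minor} $f^\pi$ is given by $f^\pi(y)=f(y\circ\pi)$. The set $\Pol(\Gamma)$ of polymorphisms is closed under minors.

\paragraph{Alternation.}
Write $x\preceq_{ab}x'$ if $x'$ arises from $x$ by turning some, possibly no, entries from $a$ into $b$. Call this step \emph{unstable} for $f$ if $f$ is not constant on $\{z:x\preceq_{ab}z\preceq_{ab}x'\}$. Inserting a point $z$ with $f(z)\ne f(x)$ into each unstable step shows that
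\begin{equation}\label{eq:unstable}
\text{every $(a,b)$-chain has at most $\alt(f)$ unstable steps.}
\end{equation}
Taking minors does not increase alternation. We always use $K\ge1$ for the bound on alternation.

\begin{proof}[Proof of Corollary~\ref{cor:main} from Theorem~\ref{thm:main}]
In (a), polymorphisms are monotone, and each $(a,b)$-chain is increasing or decreasing. Hence $\alt(f)\le|B|-1$. In (b), suppose that a polymorphism changes its value $2m-1$ times along a chain, which we may take to be increasing. Then every word of $\{0,1\}^m$ is a subsequence of its values. The corresponding $m$ inputs form a matrix with columns in $P$, so $Q=\{0,1\}^m$, a contradiction.
\end{proof}

\paragraph{Shapley value.}
A coordinate $i$ is \emph{$S$-pivotal} at $x\in S^\Omega$ if $f(x)$ can be changed by replacing $x_i$ with another element of $S$.

\begin{definition}[Shapley value]
For $f:A^\Omega\to B$ and $i\in\Omega$, let
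\[
\Phi_f(i):=\sum_{\emptyset\ne S\subseteq A}\ \Pr_{\mu\sim\Delta(S),\ x\sim\mu^\Omega}[\,i\text{ is $S$-pivotal at }x\,].
\]
\end{definition}

For monotone Boolean $f$, this is Owen's integral formula~\cite{Owe72} for the classical Shapley value. Classical Shapley values sum to at most one. We need a corresponding bound that also allows partial changes inside blocks of coordinates.

\begin{lemma}\label{lem:total}
Let $\alt(f)\le K$, $\pi:\Omega\to[n]$, and $\emptyset\neq S\subseteq A$. Call $i\in[n]$ \emph{sensitive} at $y\in S^n$ if, for some $b\in S$, the value $f(y\circ\pi)$ can be changed by resetting a subset of $\pi^{-1}(i)$ to $b$. For $\mu\sim\Delta(S)$ and $y\sim\mu^n$, the expected number of sensitive indices is at most $K|A|^2$. In particular, $\sum_i\Phi_f(i)\le 2^{|A|}K|A|^2$.
\end{lemma}

\begin{proof}
Fix distinct $a,b\in S$, and count only indices with $y_i=a$ that are sensitive by way of $b$. It suffices to bound their expected number by $K$.

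Condition on $T=\{i:y_i\in\{a,b\}\}$ and on $y$ outside $T$, and put $m=|T|$. The ratio $\mu(b)/(\mu(a)+\mu(b))$ is uniform in $[0,1]$ and independent of the entries of $\mu$ outside $\{a,b\}$. It therefore stays uniform under the conditioning. So $y$ is distributed as $y^j$, where $j$ is uniform in $\{0,\dots,m\}$ and $y^0,\dots,y^m$ turns the entries in $T$ from $a$ into $b$ in a uniformly random order.

Let $n_j$ be the expected count at $y^j$, so $n_m=0$. Given $y^j$ with $j<m$, the next entry to change is uniform among $m-j$ candidates. Thus the step from $y^j\circ\pi$ to $y^{j+1}\circ\pi$ is unstable with probability at least $n_j/(m+1)$. By~\eqref{eq:unstable}, $\sum_j n_j/(m+1)\le K$. For the last assertion, take $\pi$ bijective.
\end{proof}

\paragraph{Juntas.}
For $h:[0,1]^n\to\R^D$, let $V_i(h)$ be the expected total variation of $h$ along a random line in direction $i$, and let $V(h)=\sum_iV_i(h)$. All our functions are Lipschitz or constant on the parts of a finite polyhedral partition, so these quantities are well defined. If $h$ is $L$-Lipschitz, the gradient of each component has $\ell_1$ norm at most $L$ almost everywhere. Hence
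\begin{equation}\label{eq:lip}
V(h)\le DL.
\end{equation}
We view $B$ as a set of points of the unit ball at pairwise distance one. Variation then counts changes of value.

The next lemma is a form of Friedgut's theorem~\cite{Fri98}; see Austin~\cite{Aus16} for the Lipschitz case. We include the standard proof, passing to binary digits as in~\cite{BKKKL92}.

\begin{lemma}\label{lem:junta}
For $L,\eps>0$ there is an integer $d(L,\eps)\ge1$ with the following property. If $\|h\|\le1$ everywhere and $V(h)\le L$, then $\E\|h-h'\|\le\eps$ for some $h'$ that depends on at most $d(L,\eps)$ coordinates and takes values in the range of $h$.
\end{lemma}

\begin{proof}
Let $e$ be the $j$th binary digit of coordinate $i$. Let $\partial_eh$ be half the difference between $h$ and $h$ with $e$ flipped, and put $I_e=\E\|\partial_eh\|$. The flip stays within a dyadic interval of length $2^{1-j}$, so $I_e\le2^{-j}V_i(h)$ and $\sum_eI_e\le L$. In the Walsh expansion over the digits,
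\[
\sum_U|U|\,\|\hat h(U)\|^2=\sum_e\E\|\partial_eh\|^2\le L,\qquad
\sum_{U\ni e}2^{-|U|}\|\hat h(U)\|^2\le\big(\E\|\partial_eh\|^{3/2}\big)^{4/3}\le I_e^{4/3}.
\]
The second estimate is $(3/2,2)$-hypercontractivity~\cite{OD14}, which holds for vector-valued functions because the noise operator is positive. The set $J=\{e:I_e\ge\tau\}$ has size at most $L/\tau$. Splitting at degree $r$ gives
\[
\sum_{U\not\subseteq J}\|\hat h(U)\|^2\le L/r+2^r\tau^{1/3}L.
\]
Choose $r$ and then $\tau$ to make this at most $\eps^2/2$. Resampling the digits outside $J$ then moves $h$ by at most $\eps$ in expectation. A suitable fixing of those digits gives $h'$.
\end{proof}

To apply this to polymorphisms, enumerate $S=\{a_0,\dots,a_s\}$. For $c\in[0,1]^s$ and $w\in[0,1]^\Omega$, define
\[
x(c,w)_i=a_{|\{l\,:\,c_l<w_i\}|},\qquad f_S(c,w)=f(x(c,w)).
\]
The spacings of a uniform $c$ form a uniform $\mu\in\Delta(S)$. Given $c$, we have $x(c,w)\sim\mu^\Omega$.

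\begin{proposition}\label{prop:var}
If $\alt(f)\le K$, then $V(f_S)\le2K|A|^3$.
\end{proposition}

\begin{proof}
As one $c_l$ increases, the input follows an $(a_1,a_0)$-chain, then an $(a_2,a_1)$-chain, and so on. So the coordinates of $c$ contribute at most $s^2K$ in total. Along a line in direction $w_i$ there are at most $s$ changes, and none unless $i$ is $S$-pivotal. By Lemma~\ref{lem:total}, the coordinates of $w$ contribute at most $sK|A|^2$.
\end{proof}

\section{Algorithms from small Shapley values}\label{sec:alg}

For $f:A^\Omega\to B$ and $\mu\in\Delta(A)$, let $\mode_f(\mu)$ be the likeliest value of $f$ under $\mu^\Omega$, with ties broken by a fixed order. Put
\[
\err_f(\mu)=\Pr_{x\sim\mu^\Omega}[f(x)\ne\mode_f(\mu)],\qquad \err(f)=\E_{\mu\sim\nu}\err_f(\mu).
\]
We call $\Gamma$ \emph{concentrated} if $\inf_{f\in\Pol(\Gamma)}\err(f)=0$.

\begin{lemma}\label{lem:equiv}
A template with bounded alternation is concentrated if and only if it satisfies the hypothesis of Theorem~\ref{thm:main}(1).
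\end{lemma}

\begin{proof}
Assume that hypothesis. Given $\eps>0$, let $d=d(2K|A|^3,\eps)$ and take a polymorphism $f$ with all Shapley values at most $\eps/d$. Fix $S$ and apply Lemma~\ref{lem:junta} to $f_S$. Resampling all the $w_i$ outside the junta changes $f_S$ with probability at most $2\eps$. Resampling one of the at most $d$ other $w_i$ does so with probability at most $\eps/d$. So for $\mu\sim\Delta(S)$, two independent samples from $\mu^\Omega$ get different values with probability at most $3\eps$. For fixed $\mu$, the probability of different values is at least $\err_f(\mu)$. Hence $\err(f)\le3\eps$.

Conversely, if $\mu\in\Delta(S)$ gives mass at least $\rho$ to each element of $S$, then a coordinate is $S$-pivotal with probability at most $\err_f(\mu)/\rho$. The other $\mu$ have measure at most $|A|^2\rho$. Thus $\Phi_f(i)\le2^{|A|}(|A|^2\rho+\err(f)/\rho)$ for every $i$ and $\rho>0$. Choose $\rho$ small and then $\err(f)$ small.
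\end{proof}

Both algorithms rely on the following rounding step.

\begin{lemma}\label{lem:round}
Let $f\in\Pol(\Gamma)$ and $(P,Q)\in\Gamma$, and let $\lambda$ be a distribution on $P$ with marginals $\lambda_1,\dots,\lambda_r$. If $\Pr_{x\sim\lambda_j^\Omega}[f(x)\ne b_j]<1/k$ for all $j$, then $(b_1,\dots,b_r)\in Q$.
\end{lemma}

\begin{proof}
Draw the columns of a matrix independently from $\lambda$. With positive probability, $f$ maps row $j$ to $b_j$ for every $j$.
\end{proof}

A solution of the \emph{Basic LP} (BLP) consists of a distribution $\lambda_v\in\Delta(A)$ for each variable and, for each constraint, a distribution on its strong relation whose marginals are the corresponding $\lambda_v$. \emph{Singleton BLP} starts with $S_v=A$ for all $v$. It repeatedly deletes $a$ from $S_v$ if no solution has $\lambda_v(a)=1$ and $\lambda_u$ supported in $S_u$ for all $u$. It accepts if all the sets are nonempty at the end. This takes polynomial time.

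\begin{theorem}\label{thm:sblp}
If $\Gamma$ is concentrated, then singleton BLP decides $\PCSP(\Gamma)$.
\end{theorem}

\begin{proof}
The values of a strongly satisfying assignment are never deleted. Conversely, suppose the algorithm accepts, and consider the polytope of solutions supported in the final sets $S_u$. The linear map $\lambda\mapsto\lambda_v$ sends it onto $\Delta(S_v)$, since the image contains every vertex. Choose $\lambda$ uniformly from the polytope, relative to its affine hull. Then each $\lambda_v$ has a bounded density on $\Delta(S_v)$. By Markov's inequality,
\[
\Pr[\,\exists v:\err_f(\lambda_v)\ge1/k\,]\le C\err(f),
\]
where $C$ depends on the instance but not on $f$. Take a polymorphism with $\err(f)<1/C$ and a solution $\lambda$ outside this event. By Lemma~\ref{lem:round}, the assignment $v\mapsto\mode_f(\lambda_v)$ weakly satisfies the instance.
\end{proof}

\begin{theorem}\label{thm:robust}
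If $\Gamma$ is concentrated, then $\PCSP(\Gamma)$ is robustly solvable.
\end{theorem}

\begin{proof}
The basic SDP has distributions $\lambda_v\in\Delta(A)$ and, for each constraint $C$, a distribution $\lambda_C$ on assignments to its variables with marginals $\lambda_v$. It also has a unit vector $z_0$ and vectors $z_{v,a}$ such that
\[
\langle z_{v,a},z_0\rangle=\lambda_v(a),\qquad
\langle z_{u,a},z_{v,b}\rangle=\Pr_{\lambda_C}[u=a,\,v=b]\quad\text{for $u,v$ in $C$}.
\]
It minimizes the average mass that $\lambda_C$ puts on assignments violating the strong form of $C$. On a $(1-\eps)$-satisfiable instance we can find a solution of value at most $2\eps$ in polynomial time. As usual, we suppress numerical precision.

For a standard Gaussian vector $g$, put $\zeta_v(a)=\langle g,z_{v,a}-\lambda_v(a)z_0\rangle$. Comparing covariances, the vectors $\zeta_v$ for $v$ in $C$ are jointly distributed as the marginals of a centered Gaussian vector $\zeta_C$ with covariance $\operatorname{diag}(\lambda_C)-\lambda_C\lambda_C^{\top}$. In the analysis of $C$ we realize them in this way. The entries of each of these vectors sum to zero.

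Let $\proj_S$ set the entries of a vector outside $S$ to zero and spread their sum evenly over $S$. Given $0<\tau\le1/|A|$ and $\sigma>0$, define
\[
S_v=\{a:\lambda_v(a)\ge\tau\},\qquad \mu_v=\proj_{S_v}(\lambda_v+\sigma\zeta_v).
\]
The vector $\mu_v$ is Gaussian in the affine hull of $\Delta(S_v)$. If $c$ is supported in $S_v$ and sums to zero, then $\langle c,\mu_v\rangle$ has variance $\sigma^2\operatorname{Var}_{a\sim\lambda_v}c(a)\ge\sigma^2\tau\|c\|^2$. So the density of $\mu_v$ is bounded in terms of $\sigma,\tau,|A|$. For any $\delta>0$ there is therefore a polymorphism $f$, independent of the instance, with
\begin{equation}\label{eq:generic}
\Pr\big[\mu_v\in\Delta(S_v)\text{ and }\err_f(\mu_v)\ge\tfrac1{2k}\big]\le\delta/k\qquad\text{for all }v.
\end{equation}

\emph{The algorithm.} Fix $0<\delta<1$. Put $M=|A|^k$, $m=\lceil M/\delta\rceil$, and $\tau_1=1/M$. For $j=1,\dots,m$, let $\sigma_j=\delta\tau_j/(4M)$, and let $f_j$ satisfy~\eqref{eq:generic} for $\tau_j,\sigma_j$. With $n_j$ the arity of $f_j$, set
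\[
\eta_j=\min\{\tau_j/4,\ 1/(8kn_j)\},\qquad \tau_{j+1}=(\delta\eta_j/(2M))^2.
\]
Finally, let $\eps=\delta\tau_{m+1}/2$. The algorithm picks $j\in[m]$ uniformly and computes the $\mu_v$ using $\tau_j,\sigma_j$. It assigns $\mode_{f_j}(\mu_v)$ to $v$ if $\mu_v\in\Delta(S_v)$, and an arbitrary value otherwise.

\emph{The analysis.} All but a $\delta$ fraction of the constraints have violating mass at most $\tau_{m+1}$. Fix such a constraint $C$. Since $\lambda_C$ has at most $M$ entries, with probability at least $1-\delta$ none lies in $(\tau_{j+1},\tau_j)$. Fix such a $j$, and let $W$ be the set of assignments of mass at least $\tau_j$. It is nonempty, and its members satisfy $C$ strongly.

Each $\zeta_C(r)$ has variance at most $\lambda_C(r)$. By Markov's inequality, with probability at least $1-2\delta$,
\[
\sigma_j\|\zeta_C\|_1\le\tau_j/4\qquad\text{and}\qquad\sum_{r\notin W}|\lambda_C(r)+\sigma_j\zeta_C(r)|\le\eta_j.
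\]
In that case $\mu_C=\proj_W(\lambda_C+\sigma_j\zeta_C)$ is a distribution on $W$, within $\ell_1$ distance $2\eta_j$ of $\lambda_C+\sigma_j\zeta_C$. An assignment giving $v$ a value outside $S_v$ is not in $W$. So, likewise, $\mu_v$ is a distribution within $2\eta_j$ of $\lambda_v+\sigma_j\zeta_v$. Thus $\mu_v$ is within $4\eta_j$ of the marginal of $\mu_C$ at $v$, and the $n_j$-fold products of these two distributions are within total variation distance $1/(4k)$.

By~\eqref{eq:generic}, outside a further event of probability $\delta$, every $v$ in $C$ has $\err_{f_j}(\mu_v)<1/(2k)$. Lemma~\ref{lem:round}, applied to $\mu_C$, then shows that $C$ is weakly satisfied. The expected fraction of violated constraints is at most $5\delta$, and $\delta$ was arbitrary.
\end{proof}

Lemma~\ref{lem:equiv} and Theorems~\ref{thm:sblp} and~\ref{thm:robust} prove Theorem~\ref{thm:main}(1).

\section{Hardness from Label Cover}\label{sec:hard}

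We connect polymorphisms to Label Cover through the following object. Let $\T=\R/\Z$. For $X\in\T^\Omega$ and $\alpha\in\T$, the point $X+\alpha$ is obtained by adding $\alpha$ to every entry.

\begin{definition}[Rotation detector]
A \emph{rotation detector} for $\Gamma$ consists of constants $D,L,\gamma>0$ and $\alpha\in\T$ and, for each polymorphism $f:A^\Omega\to B$, a map $F_f$ from $\T^\Omega$ to the unit ball of $\R^D$, such that
\begin{enumerate}
\item[(D1)] $F_{f^\pi}(X)=F_f(X\circ\pi)$ for all $\pi$ and $X$;
\item[(D2)] $F_f$ is $L$-Lipschitz;
\item[(D3)] $\|F_f(X+\alpha)-F_f(X)\|\ge\gamma$ for all $X$.
\end{enumerate}
\end{definition}

We first construct a detector, then decode it into short lists of coordinates, and finally give the reduction.

\subsection{Shapley value under random arc minors}

In this subsection we rescale the circle to $\R/2N\Z$ for an integer $N\ge3$. This affects only Lipschitz constants. Let $f:A^\Omega\to B$ have alternation at most $K$.

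A vector $u\in[0,1]^{\Z_N}$ defines cut points $\beta_i=2i+u_i$ and arcs $[\beta_i,\beta_{i+1})$ for $i\in\Z_N$. Given a placement $X$ of $\Omega$ on the circle, let $\pi_{X,u}(\omega)$ be the index of the arc containing $X(\omega)$. For $y\in A^{\Z_N}$, put
\[
G_X(u,y)=f(y\circ\pi_{X,u}),\qquad
\rho_f(X,X')=\max_y\ \Pr_u[G_X(u,y)\ne G_{X'}(u,y)].
\]
For fixed $u$, the function $G_X(u,\cdot)$ is a minor of $f$. Increasing $u_i$ alone either leaves the input of $f$ unchanged or moves it along a $(y_i,y_{i-1})$-chain. Therefore
\begin{equation}\label{eq:line}
G_X\text{ changes its value at most $K$ times along any line in direction }u_i.
\end{equation}

\begin{lemma}\label{lem:lip}
$\rho_f(X,X')\le4NK\|X-X'\|_\infty$.
\end{lemma}

\begin{proof}
Fix $y$, and let $\delta=\|X-X'\|_\infty$. We may assume $0<\delta<1/2$. Partition $\Omega$ into the sets $\Omega_i=X^{-1}([2i-\frac12,2i+\frac32))$. For $\omega\in\Omega_i$, both $X(\omega)$ and $X'(\omega)$ lie in $(2i-1,2i+2)$, and we regard them as real numbers in that interval. The only cut point in the interval is $\beta_i$.

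Switch from $X$ to $X'$ on one set $\Omega_i$ at a time. It suffices to show that each switch changes the value with probability at most $4K\delta$. For the switch on $\Omega_i$, we may assume $y_i\neq y_{i-1}$. Fix all $u_j$ with $j\ne i$, which fixes the input outside $\Omega_i$. For real $\beta$, let $z(\beta)$ be the input that gives $\omega\in\Omega_i$ the value $y_{i-1}$ if $X(\omega)<\beta$, and $y_i$ otherwise.

The inputs before and after the switch both lie between $z(\beta_i-\delta)$ and $z(\beta_i+\delta)$ in the order $\preceq_{y_iy_{i-1}}$. If their values differ, the step from $z(\beta_i-\delta)$ to $z(\beta_i+\delta)$ is unstable. By~\eqref{eq:unstable}, this cannot happen for $K+1$ values of $\beta_i$ at pairwise distance at least $2\delta$. So the values for which it happens are covered by $K$ intervals of length $4\delta$.
\end{proof}

\begin{lemma}\label{lem:cyclic}
For every $\eps>0$ there are $N$ and $\eta>0$, depending only on $\eps,K,|A|$, such that the following holds. If $\rho_f(X,X+2)\le\eta$ for some $X$, then $f$ has a minor $g$ with $\err(g)\le6\eps$.
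\end{lemma}

\begin{proof}
Let $d=d(4K^2|A|^3,\eps)$, $N=d^2+2$, and $\eta=\eps/N$. Write $g_u=G_X(u,\cdot)$. Fix a nonempty $S\subseteq A$, and consider
\[
h(c,u,w)=(g_u)_S(c,w)=G_X(u,x(c,w)),\qquad w\in[0,1]^{\Z_N}.
\]
By Proposition~\ref{prop:var}, the coordinates of $c$ and $w$ contribute at most $2K|A|^3$ to $V(h)$. Moving $u_i$ resets part of arc $i$ to $y_{i-1}$, or part of arc $i-1$ to $y_i$, where $y=x(c,w)$. So if $h$ is not constant on the line through $(c,u,w)$ in direction $u_i$, then $i$ or $i-1$ is sensitive at $y$ for $\pi_{X,u}$. By~\eqref{eq:line} and Lemma~\ref{lem:total}, the coordinates of $u$ contribute at most $2K^2|A|^2$.

Lemma~\ref{lem:junta} now gives $J\subseteq\Z_N$ with $|J|\le d$ such that $h$ agrees, except with probability $\eps$, with a function of $c$ and $(u_i,w_i)_{i\in J}$.

Let $\sigma$ be the cyclic shift, $(\sigma u)_i=u_{i+1}$. Then $G_{X+2}(u,y)=G_X(\sigma u,\sigma y)$. By hypothesis, $h(c,u,w)\ne h(c,\sigma u,\sigma w)$ with probability at most $\eta$. Since $N>d^2$, some $0\le r<N$ has $J\cap(J+r)=\emptyset$. Shifting $r$ times, we see that $h$ also agrees with a function of $c$ and $(u_i,w_i)_{i\in J+r}$, except with probability $\eps+N\eta=2\eps$.

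Thus resampling the pairs $(u_i,w_i)$ outside $J$ changes $h$ with probability at most $2\eps$, and resampling those in $J$ changes it with probability at most $4\eps$. For independent $(u,w)$ and $(u',w')$, this gives
\[
\E_u\,\E_{\mu\sim\Delta(S)}\err_{g_u}(\mu)\le\Pr[h(c,u,w)\ne h(c,u',w')]\le6\eps.
\]
The first inequality follows by fixing $c,u,u',w'$. Average over $S$ and choose the best $u$.
\end{proof}

\begin{lemma}\label{lem:detector}
If $\Gamma$ has bounded alternation and is not concentrated, then it has a rotation detector.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cyclic}, there are $N$ and $\eta>0$ with $\rho_f(X,X+2)>\eta$ for all $f\in\Pol(\Gamma)$ and all $X$. Take an integer $q\ge4NK/\eta$, and divide $[0,1]^{\Z_N}$ into cubes $Z$ of side $1/q$. Let $F_f(X)$ be the vector of the $D=q^N|A|^N|B|$ numbers
\[
p_X(Z,y,b)=\Pr_{u\in Z}[G_X(u,y)=b],
\]
divided by $\sqrt D$. Property (D1) holds because $\pi_{X\circ\pi,u}=\pi_{X,u}\circ\pi$. By Lemma~\ref{lem:lip}, each of these numbers is $4NKq^N$-Lipschitz in $X$, which gives (D2).

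For (D3), put $X'=X+2$ and take $y$ attaining $\rho_f(X,X')$. Choose a uniform cube $Z$ and independent $u,u'\in Z$. Changing one coordinate at a time and using~\eqref{eq:line},
\[
\Pr[G_X(u,y)\ne G_X(u',y)]\le NK/q\le\eta/4.
\]
Hence $\Pr[G_{X'}(u,y)\ne G_X(u',y)]\ge3\eta/4$. Subtracting the two probabilities gives
\[
\E_Z\sum_bp_X(Z,y,b)\,\big(p_X(Z,y,b)-p_{X'}(Z,y,b)\big)\ge\eta/2.
\]
So $p_X$ and $p_{X'}$ differ by at least $\eta/2$ in some entry, and (D3) holds with $\gamma=\eta/(2\sqrt D)$. On the circle $\R/\Z$, the rotation is $\alpha=1/N$.
\end{proof}

\subsection{Decoding a rotation detector}

This subsection and the next follow the scheme of~\cite{OAI26a}. Consider lists $\Lambda(I)$ indexed by the sets $I\subseteq[R]$ with $1\le|I|\le m$. Call them \emph{separated} if $\Lambda(I)\cap\Lambda(I')=\emptyset$ whenever $\max I<\min I'$. The next lemma is a deterministic version of the alignment lemma of~\cite{OAI26a}. We prove it with the classical fact that finite supports over $(\mathbb Q,<)$ have a least element.

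\begin{lemma}\label{lem:align}
For all $m,d$ there is $R$ with the following property. For any separated nonempty lists of size at most $d$, there are $H\subseteq[R]$ of size $m$ and a map $o$ from labels to $H$ such that $o(\ell)\in I$ whenever $\emptyset\ne I\subseteq H$ and $\ell\in\Lambda(I)$.
\end{lemma}

\begin{proof}
Enumerate each list as $\Lambda(I)_1,\dots,\Lambda(I)_d$, allowing repetitions. If $R$ is large, Ramsey's theorem gives $H^*\subseteq[R]$ of size $3m$ on which the truth of $\Lambda(I)_p=\Lambda(I')_{p'}$ depends only on $p,p'$ and the order type of the pair $(I,I')$.

For nonempty $I,I'\subseteq\mathbb Q$ of size at most $m$, declare $(I,p)\sim(I',p')$ if equality holds for that order type. Any three such sets embed together in $H^*$, so $\sim$ is an equivalence relation. The automorphisms of $(\mathbb Q,<)$ act on its classes. A finite set \emph{supports} a class if every automorphism fixing the set pointwise fixes the class. Thus $I$ supports the class of $(I,p)$. The empty set supports no class, because by separation a large translation moves $(I,p)$ to an inequivalent pair.

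Let $I$ be a support of minimum size of a class $C$. We claim that every support $I'$ of $C$ contains $I$. Otherwise take $x\in I\setminus I'$, and let $U$ be the largest interval around $x$ that avoids $I\setminus\{x\}$. For $x'\in U$, let $C(x')$ be the image of $C$ under an automorphism that fixes $I\setminus\{x\}$ and sends $x$ to $x'$. This is well defined since $I$ supports $C$. For $x'$ slightly above $x$, the automorphism can be chosen to fix $I'$ too, so $C(x')=C(x)$. The automorphisms $g$ fixing $I\setminus\{x\}$ are transitive on increasing pairs in $U$ and satisfy $gC(z)=C(gz)$. Hence $C(\cdot)$ is constant on $U$. So $I\setminus\{x\}$ supports $C$, contradicting minimality.

Let $H$ be any $m$-subset of $H^*$, viewed inside $\mathbb Q$. If $\ell$ occurs in a list indexed by a subset of $H$, all such occurrences $(I,p)$ lie in one class. Let $o(\ell)$ be an element of the least support of that class. Define $o$ arbitrarily on other labels.
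\end{proof}

A \emph{tower} of length $R$ is a sequence of polymorphisms $f_i:A^{\Omega_i}\to B$, $i\in[R]$, with maps $\pi_{i,i+1}:\Omega_i\to\Omega_{i+1}$ such that $f_{i+1}=f_i^{\pi_{i,i+1}}$. For $i\le j$, write $\pi_{ij}$ for the composite map.

\begin{lemma}\label{lem:lists}
Suppose that $\Gamma$ has a rotation detector. Then there are $m,d,R$ and a rule that assigns, to each tower of length $R$ and each $I\subseteq[R]$ with $1\le|I|\le m$, a nonempty set $J(I)\subseteq\bigsqcup_{i\in I}\Omega_i$ of size at most $d$, such that
\begin{enumerate}
\item $J(I)$ depends only on $I$, $f_{\min I}$, and the maps $\pi_{ij}$ with $i,j\in I$;
\item the images $\Lambda(I)\subseteq\Omega_R$ of the sets $J(I)$ under the maps $\pi_{iR}$ are not separated.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose constants in the following order, with $m$ and $q$ integers:
\[
\kappa=\frac{\gamma}{4\,d(DL,\gamma/8)},\quad m>\frac{2DL}{\kappa},\quad q\ge\frac{8Lm}{\kappa},\quad
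\xi=\frac{\kappa}{8m(q+1)^m},\quad d=q^m\,d(DLm,\xi).
\]
Take $R$ from Lemma~\ref{lem:align}.

\emph{The lists.} For $t\in\{1/q,2/q,\dots,1\}^I$ and $\theta=(\theta_i)_{i\in I}$ with $\theta_i\in[0,1]^{\Omega_i}$, let
\[
h_{I,t}(\theta)=F_{f_{\min I}}\Big(\sum_{i\in I}t_i\,\theta_i\circ\pi_{\min I,i}\bmod1\Big).
\]
This function is $mL$-Lipschitz. By~\eqref{eq:lip} and Lemma~\ref{lem:junta}, it is within $\xi$ in expectation of a function of at most $d(DLm,\xi)$ coordinates. Choose a nonempty set of this many or fewer coordinates that works, by a fixed rule, and let $J(I)$ be the union of these sets over $t$. The first assertion holds.

Suppose that the lists $\Lambda(I)$ of some tower are separated. Take $H$ and $o:\Omega_R\to H$ from Lemma~\ref{lem:align}, and extend $o$ to every $\Omega_i$ by composing with $\pi_{iR}$. Then $o(J(I))\subseteq I$ for all nonempty $I\subseteq H$. For $t,s\in[0,1]^H$ and $\theta=(\theta_i)_{i\in H}$, define
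\[
\Psi_{t,\theta}(s)=F_{f_1}\Big(s\circ o+\sum_{i\in H}t_i\,\theta_i\circ\pi_{1i}\bmod1\Big),\qquad
w_j(t,\theta)=\E\|\Psi_{t,\theta}(s)-\Psi_{t,\theta}(s')\|,
\]
where $s$ is uniform and $s'$ is $s$ with coordinate $j$ resampled. By (D2),
\begin{equation}\label{eq:cont}
|w_j(t,\theta)-w_j(t',\theta)|\le2L\|t-t'\|_1.
\end{equation}

\emph{Some $w_i$ is small and some $w_j$ is large.} The function $\Psi=\Psi_{t,\theta}$ is $L$-Lipschitz, so $\sum_jw_j\le V(\Psi)\le DL<m\kappa/2$. By (D3), $\|\Psi(s)-\Psi(s+\alpha\bmod1)\|\ge\gamma$, and both arguments are uniform. For an independent uniform $s''$, the triangle inequality and Lemma~\ref{lem:junta} give
\[
\gamma/2\le\E\|\Psi(s)-\Psi(s'')\|\le\gamma/4+d(DL,\gamma/8)\max_jw_j.
\]
For the upper bound, resample the coordinates outside the junta together and the others one at a time. Hence, for all $t$ and $\theta$,
\begin{equation}\label{eq:minmax}
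\min_iw_i(t,\theta)<\kappa/2,\qquad\max_jw_j(t,\theta)\ge\kappa.
\end{equation}

\emph{A layer of weight zero has small $w_j$.} Let $t\in\{0,1/q,\dots,1\}^H$ have $t_i=1$ and $t_j=0$, and let $I$ be its support. Obtain $\theta^s$ from $\theta$ by replacing $\theta_i$ with $\theta_i+s\circ o\bmod1$. By (D1) and $t_i=1$, we have $\Psi_{t,\theta}(s)=h_{I,t}(\theta^s)$, where $t$ and $\theta^s$ are restricted to $I$.

For fixed $s,s'$ and uniform $\theta$, both $\theta^s$ and $\theta^{s'}$ are uniform. If $s$ and $s'$ differ only at $j$, then $\theta^s$ and $\theta^{s'}$ agree on $J(I)$, because $j\notin I$. Consequently $\E_\theta w_j(t,\theta)\le2\xi$. There are at most $m(q+1)^m$ such pairs $(t,j)$, so we can fix one $\theta$ with $w_j(t,\theta)\le\kappa/4$ for all of them. Rounding to the grid and using~\eqref{eq:cont},
\begin{equation}\label{eq:zero}
w_j(t,\theta)\le\kappa/2\qquad\text{for all }t\in[0,1]^H\text{ with }t_j=0\text{ and }\max_it_i=1.
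\end{equation}

\emph{The contradiction.} Consider the map of $[0,1]^H$ that replaces each $t_j$ with the point of $[0,1]$ nearest to $t_j+\kappa/2-w_j(t,\theta)$. It is continuous, so by Brouwer's theorem it has a fixed point $t$. At that point $w_i<\kappa/2$ forces $t_i=1$, and $w_j\ge\kappa$ forces $t_j=0$. By~\eqref{eq:minmax}, such $i$ and $j$ both exist. This contradicts~\eqref{eq:zero}.
\end{proof}

\subsection{Reduction}

A \emph{Label Cover} instance is a bipartite multigraph $(U\cup V,E)$ with a map $\pi_e:\Sigma_U\to\Sigma_V$ on each edge. A labeling satisfies $e=(u,v)$ if $\pi_e$ sends the label of $u$ to that of $v$. The \emph{value} of the instance is the largest fraction of edges satisfied by a labeling. By the PCP theorem and parallel repetition~\cite{ALMSS98,Raz98}, for each $\eps>0$ there are alphabets for which it is NP-hard to distinguish value $1$ from value at most $\eps$. We use the layered product of~\cite{DGKR05}.

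\begin{theorem}\label{thm:hard}
If $\Gamma$ has a rotation detector, then the conclusion of Theorem~\ref{thm:main}(2) holds.
\end{theorem}

\begin{proof}
Take $m,d,R$ from Lemma~\ref{lem:lists}, and start from Label Cover with $\eps<1/(2\cdot4^Rd^2)$. For $j\in[R]$, let $\Omega_j=\Sigma_V^{j-1}\times\Sigma_U^{R-j}$. For each tuple $\mathbf q\in V^{j-1}\times U^{R-j}$, create a table of variables $(\mathbf q,x)$ with $x\in A^{\Omega_j}$.

A sequence of edges $e_p=(u_p,v_p)$, $p\in[R-1]$, determines the tuples
\[
\mathbf q_j=(v_1,\dots,v_{j-1},u_j,\dots,u_{R-1})
\]
and the maps $\pi_{j,j+1}:\Omega_j\to\Omega_{j+1}$ that apply $\pi_{e_j}$ in position $j$. For every such sequence we do the following.
\begin{enumerate}
\item Identify $(\mathbf q_{j+1},x)$ with $(\mathbf q_j,x\circ\pi_{j,j+1})$ for all $j<R$ and $x\in A^{\Omega_{j+1}}$.
\item For each $(P,Q)\in\Gamma$ and each matrix with rows $x^1,\dots,x^r\in A^{\Omega_1}$ and columns in $P$, add a constraint $(P,Q)$ on $(\mathbf q_1,x^1),\dots,(\mathbf q_1,x^r)$.
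\end{enumerate}
Each sequence contributes the same constant number $T$ of constraints, and the construction takes polynomial time. Put $\delta=1/(2T+2)$.

\paragraph{Completeness.}
Given a labeling satisfying all edges, assign to $(\mathbf q,x)$ the entry of $x$ at the tuple of labels of $\mathbf q$. This respects the identifications. On each constraint it selects a column of the matrix, which lies in $P$.

\paragraph{Soundness.}
Suppose that the Label Cover value is at most $\eps$, and that some assignment weakly satisfies a $1-\delta$ fraction of the constraints. For at least half of the edge sequences, the table of $\mathbf q_1$ is then a polymorphism. For these sequences, the identifications make the tables of $\mathbf q_1,\dots,\mathbf q_R$ a tower. Define $J(I)$ by the rule of Lemma~\ref{lem:lists} whenever the table of $\mathbf q_{\min I}$ is a polymorphism, and let it be empty otherwise. For a random sequence, the lists $\Lambda(I)$ fail to be separated with probability at least $1/2$.

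Now fix $I,I'$ with $p=\max I<\min I'$, and fix all edges except $e_p$. The maps between layers of $I$ do not involve $e_p$, and neither do those between layers of $I'$. So $J(I)$ is a function of $u_p$, and $J(I')$ is a function of $v_p$. Label each $u_p\in U$ by position $p$ of a random element of $J(I)$, and each $v_p\in V$ by position $p$ of a random element of $J(I')$. Use any label when the set is empty.

If $\Lambda(I)$ meets $\Lambda(I')$, this labeling satisfies $e_p$ with probability at least $1/d^2$. Hence the two lists meet with probability at most $d^2\eps$. There are at most $4^R$ pairs $(I,I')$, and $4^Rd^2\eps<1/2$, a contradiction.
\end{proof}

Lemmas~\ref{lem:equiv} and~\ref{lem:detector} and Theorem~\ref{thm:hard} prove Theorem~\ref{thm:main}(2).

\section{Symmetric polymorphisms and larger domains}\label{sec:sym}

We first complete the proof of Theorem~\ref{thm:main}.

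\begin{proposition}
A template with bounded alternation and $A=\{0,1\}$ is concentrated if and only if it has symmetric polymorphisms of arbitrarily large arity.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:total}, a symmetric polymorphism of arity $n$ has Shapley values $O(K/n)$. Lemma~\ref{lem:equiv} then gives one direction.

For the other, identify $\mu$ with $p=\mu(1)$, and take any $2kK+1$ distinct primes. Around the fractions $j/n$, where $n$ is one of these primes and $0<j<n$, choose disjoint intervals of positive length in $[0,1]$. Take a polymorphism $f$ with $\err(f)$ so small that each interval contains a point $p'$ with $\err_f(p')<1/(2k)$. Call a fraction $p$ \emph{bad} if $\err_f(p)\ge1/k$.

For uniform $w\in[0,1]^\Omega$, the inputs $x(p)_i=\mathbf 1[w_i<p]$ form a chain as $p$ increases. Within the interval of a bad fraction, $f(x(\cdot))$ changes its value with probability at least $1/(2k)$. So at most $2kK$ fractions are bad, and one of the primes $n$ has no bad fraction. Also $\err_f(0)=\err_f(1)=0$. Lemma~\ref{lem:round}, applied to the empirical distribution of the columns of a matrix, shows that
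\[
g(x_1,\dots,x_n)=\mode_f\big((x_1+\dots+x_n)/n\big)
\]
is a polymorphism. It is symmetric, and the primes can be taken arbitrarily large.
\end{proof}

This equivalence fails on three elements. The BLP+Affine algorithm decides a PCSP exactly when there are block-symmetric polymorphisms whose smallest block is arbitrarily large~\cite{BGWZ20}. Here block-symmetric means invariant under permutations within each block of a partition of the coordinates. The obstruction below combines cycles of lengths two and three, as does an example of Opr\v{s}al reported in~\cite{BGWZ20}.

\begin{theorem}
Let $A=\{-2,-1,1\}$ and $B=\{0,1\}$. Let $\Gamma$ consist of $(\le,\le)$ and the pair
\[
P=\{x\in A^6:x_1+\dots+x_6=0\},\qquad Q=\{0,1\}^6\setminus\{0^6,1^6\}.
\]
Then $\Gamma$ falls in the first case of Theorem~\ref{thm:main}, but it has no block-symmetric polymorphism whose blocks all have size at least two.
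\end{theorem}

\begin{proof}
Choose $w_1,\dots,w_n\in[1,2]$ linearly independent over $\mathbb Q$, and let $f_n(x)=\mathbf 1[\sum_iw_ix_i>0]$. This function is monotone, and the weighted sum never vanishes on $A^n$. For a matrix with columns in $P$, the six weighted row sums add up to zero, so both signs occur. Thus $f_n$ is a polymorphism, and $f_1$ shows that $\Gamma$ is a template. For $\nu$-almost every $\mu$ the mean of $\mu$ is nonzero, and then $\err_{f_n}(\mu)\to0$ by Chebyshev's inequality. Hence $\Gamma$ is concentrated, and Lemma~\ref{lem:equiv} applies.

Given blocks of size at least two, divide each into pairs and triples. Build a matrix with six rows. On each pair, let the rows alternate between $(-1,1)$ and $(1,-1)$. On each triple, let them run twice through the rotations of $(-2,1,1)$. Every column is in $P$, and the rows differ only by permutations within blocks. A block-symmetric function maps this matrix to a constant tuple, which is not in $Q$.
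\end{proof}

Finally, we show what is at stake in dropping linearity of the order.

\begin{proposition}
Let $\le$ be the lattice order on $\{\bot,0,1,\top\}$ in which $0$ and $1$ are incomparable. For every Boolean template $\Gamma$, the template $\Gamma'=\Gamma\cup\{(\le,\le)\}$ on this domain defines a PCSP that is polynomial time equivalent to $\PCSP(\Gamma)$.
\end{proposition}

\begin{proof}
Any map on $\{0,1\}$ extends to a monotone map fixing $\bot$ and $\top$, so $\Gamma'$ is a template. The reduction from $\Gamma$ to $\Gamma'$ is the identity.

In an instance of $\Gamma'$, call a variable Boolean if it occurs in a constraint of $\Gamma$. Two Boolean variables joined by a directed path of order constraints must be equal in every solution. Identify all such pairs, and discard the order constraints and the remaining variables. A solution of the resulting instance, strong or weak, extends to the original one. Indeed, give each discarded variable the join of the values of the Boolean variables that reach it, or $\bot$ if there are none.
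\end{proof}

\end{document}
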